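\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{3d Mirror Symmetry and Nonabelian Gale Duality}
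\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Gale duality from abelian gauge theories to a class of theories whose gauge group is, up to isogeny, a product of a torus and any number of copies of $SL_2$. A theory in this class is given by a bipartite graph and a rational subspace. Its mirror is obtained by exchanging the two colors and passing to the orthogonal complement. The class contains all hypertoric theories, and all good quiver gauge theories with dimensions at most $2$ on an arbitrary quiver. We prove that mirror theories have the same superconformal index, for all values of the K\"ahler and equivariant parameters and of their fluxes. For the polarized theories in the class, which include all of these quiver theories, we prove that the Coulomb branch is isomorphic to the Higgs branch of the mirror.
\end{abstract}

\maketitle
\setlength{\parskip}{1ex}
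\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and background in physics}

A complex reductive group $G$ and a symplectic representation $M$ determine a 3d $\mathcal N=4$ gauge theory. Its Higgs branch is the Hamiltonian reduction $\cM_H=\Spec \CC[\mu^{-1}(0)]^G$. Its Coulomb branch $\cM_C$ was defined by Braverman--Finkelberg--Nakajima \cite{BFN} when $M=T^*N$. Intriligator and Seiberg \cite{IS} discovered that some of these theories come in \emph{mirror pairs}. The two members of a pair should have the same partition functions once K\"ahler and equivariant parameters are exchanged, and the Coulomb branch of each should be the Higgs branch of the other.

When $G$ is a torus the picture is complete. The theory is an arbitrary integer matrix, and the mirror is its Gale dual \cite{KS}. Smirnov and Zhou \cite{SZ} proved mirror symmetry for the vertex functions and elliptic stable envelopes of smooth hypertoric varieties, in the form proposed by Aganagic--Okounkov \cite{AO}.

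For nonabelian $G$ a mirror gauge theory is not expected to exist in general, and the main theorems concern theories arranged along a line or a circle. Nakajima--Takayama \cite{NT} identified the Coulomb branches of affine type $A$ with bow varieties. In finite type $A$, Botta--Rim\'anyi \cite{BR} and Botta--Dinkins \cite{BD} proved mirror symmetry for stable envelopes and for vertex functions. For other quivers, results such as \cite{DKK} compare the two branches of a single theory and do not produce a second theory. Physicists have proposed mirrors for certain wild quivers, notably the star-shaped ones \cite{BTX} and those built from linear quivers by abelian operations \cite{Dey}.

In this paper we construct a nonabelian class with the two features of the hypertoric one. Its combinatorial input is an arbitrary graph, and it is closed under an explicit involution. We then prove mirror symmetry for the whole class.

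\subsection{Nonabelian Gale duality}

A \emph{diagram} $\sD=(\Gamma,L)$ consists of a bipartite graph $\Gamma$ with a set $P$ of tails, all of whose vertices have valence at least $3$, and a subspace $L\subset \QQ^P$. In the associated gauge theory, a black vertex is a gauge group $SL_2$, a white vertex is a tree of trifundamental representations, and $L$ is the abelian part of the gauge group (Section \ref{sec-basic}). The \emph{dual diagram} is
$$
\sD^!=(\Gamma^!,L^\perp),
$$
where $\Gamma^!$ is $\Gamma$ with the colors exchanged. If $\Gamma$ has no vertices, this is Gale duality.

The Higgs branch of a diagram need not have a symplectic resolution, and when it has one the torus fixed points need not be isolated. We therefore work with the \emph{superconformal index} $I_\sD(a,z)$, the partition function on $S^1\times_q S^2$, which requires neither. For cotangent bundles of Grassmannians it is a pairing of two vertex functions, as we show in the cases we need (Proposition \ref{factor}). It is a series in $\hbar^{1/2}$ and $(q/\hbar)^{1/2}$. Each equivariant parameter $a_p$ and each K\"ahler parameter $z_p$ is a pair consisting of a flux and a fugacity, and $\langle a,z\rangle$ denotes the monomial that pairs fluxes with fugacities.

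\begin{Theorem}[Theorem \ref{main}]
For every diagram $\sD$,
$$
\langle a,z\rangle\, I_\sD(a,z)= I_{\sD^!}(z,a^{-1})\Big|_{\hbar\mapsto q/\hbar}.
$$
\end{Theorem}

Up to inverting $a$ and $z$, this is the identification of parameters found in \cite{SZ}.

\subsection{Higgs and Coulomb branches}

A diagram is \emph{polarized} if each of its trifundamentals meets a tail. In that case $M=T^*N$.

\begin{Theorem}[Corollary \ref{hilbert} and Theorem \ref{branches}]
\begin{enumerate}[1)]
\item For every diagram, the monopole formula of $\sD$ is the equivariant Hilbert series of $\cM_H(\sD^!)$.
\item If $\sD$ is polarized, there is a graded Poisson isomorphism $\cM_C(\sD)\cong \cM_H(\sD^!)$.
\end{enumerate}
\end{Theorem}

Here is what these theorems say about quivers. Let $Q$ be a connected quiver, with loops and multiple arrows allowed. Let $(n_{ij})$ be the adjacency matrix of its underlying graph, with loops counted twice.

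\begin{Corollary}[see Proposition \ref{scope}] \label{quiver}
Let $\mathbf v$ be a dimension vector with all $v_i\in\{1,2\}$, and let $\mathbf w\neq 0$ be a framing. Assume that $w_i+\sum_j n_{ij}v_j\geq 4$ whenever $v_i=2$.
\begin{enumerate}[1)]
\item The quiver gauge theory has an explicit mirror gauge theory with the same index.
\item Its Coulomb branch is isomorphic to the Higgs branch of the mirror.
\item If moreover $\sum_{j:\,v_j=2}n_{ij}\leq 2$ whenever $v_i=2$, then the affine Nakajima quiver variety is isomorphic to the Coulomb branch of the mirror.
\end{enumerate}
\end{Corollary}

The inequality in the hypothesis holds for every theory that is good in the sense of \cite{GW}. The quiver itself may be wild and nonplanar.

Two statements are not proved here. We make no claim about elliptic stable envelopes. For unpolarized $\sD$ we do not compare $\cM_H(\sD^!)$ with the Coulomb branch of noncotangent type of \cite{BDFRT}; in that case we obtain the equality of indices and the monopole formula only.

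\subsection{Method and earlier work}

We write both indices as one integral, with a variable at every vertex of either color and a self-dual kernel on every edge. Integrating out the white vertices gives $I_\sD$, and integrating out the black ones gives $I_{\sD^!}$.

The local moves come from physics. The kernel is the theory $T[SU(2)]$ of Gaiotto--Witten \cite{GW}. The view of abelian mirror symmetry as a Fourier transform is due to Kapustin--Strassler \cite{KS}, and the abelian index identities are in \cite{KSV,KW}. The duality for a single vertex was proposed by Benini--Tachikawa--Xie \cite{BTX}. It was studied through sphere partition functions in \cite{BP,NTY}, through Hilbert series and indices in \cite{CHMZ,RW}, and through Coulomb branches in \cite{BFN3}. Dualizing a linear quiver one block at a time is the method of \cite{CHMPS}. To our knowledge the duality for arbitrary graphs is new, as are the two theorems above in this generality.

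\subsection{Structure of the paper}

Section 2 introduces diagrams and proves that their moment maps cut out complete intersections. Section 3 defines the index. Section 4 derives the one nonabelian identity that we need from the vertex functions of $T^*Gr(2,3)$ and $T^*Gr(1,3)$. Mirror symmetry for the index is proved in Section 5, and for the two branches in Section 6.

\section{Gauge theories of diagrams}

\subsection{Basic construction} \label{sec-basic}

\begin{Definition}
A \emph{diagram} is a pair $\sD=(\Gamma,L)$ as follows. $\Gamma$ is a finite bipartite graph with black and white vertices, multiple edges allowed, together with a finite set $P$ of \emph{tails}. A tail is attached to a black vertex, to a white vertex, or to nothing, and is called black, white or free accordingly. Every vertex $v$ has valence $\val(v)\geq 3$, tails included. Finally, $L$ is a subspace of $\QQ^P$.

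The \emph{dual} of $\sD$ is $\sD^!=(\Gamma^!,L^\perp)$, where $\Gamma^!$ is obtained by exchanging the colors and $L^\perp$ is taken for the standard form.
\end{Definition}

For each white vertex of valence $k$, choose a trivalent tree whose $k$ leaves are the edges and tails at that vertex. It has $k-2$ trivalent \emph{nodes} and $k-3$ \emph{inner edges}. Our results hold for all choices of trees. Let $\Sigma$ be the set of black vertices and inner edges, and put
$$
\mathfrak g=\fsl_2^{\oplus\Sigma}\oplus L_\CC .
$$
Let $\pm x_\sigma$ be the weights of the standard representation of the factor $\sigma\in\Sigma$, and let $\xi_p$ be the coordinates on $\QQ^P$. The representation $M$ is the sum of the following \emph{blocks}.
\begin{enumerate}[(i)]
\item Each node gives a \emph{trifundamental} $\CC^2\otimes\CC^2\otimes\CC^2$, with one tensor factor, or \emph{leg}, for each of its half-edges. If the half-edge lies on an inner edge $\sigma$ or leads to a black vertex $\sigma$, the factor $\sigma$ acts on the leg. If the half-edge is a tail $p$, the leg has weights $\pm\xi_p/2$.
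\item Each black tail $p$ at a vertex $v$ gives a \emph{doublet} $T^*\CC^2$, with weights $\pm(\xi_p+x_v)$, $\pm(\xi_p-x_v)$.
\item Each free tail $p$ gives a \emph{singlet} $T^*\CC$, with weights $\pm\xi_p$.
\end{enumerate}
The gauge group $G$ is the connected subgroup of $Sp(M)$ with Lie algebra $\mathfrak g$. Its cocharacters are the rational points of the Cartan subalgebra $\ft$ on which all weights of $M$ are integers.

Let $\Omega$ be a multiset containing one weight from each pair $\pm\nu$ of weights of $M$. For $m\in\RR^\Sigma\oplus\RR^P$ set
$$
2\Delta(m)=\sum_{\nu\in\Omega}|\nu(m)|-4\sum_{\sigma\in\Sigma}|x_\sigma(m)| .
$$

\begin{Lemma} \label{positive}
$\Delta(m)>0$ for all $m\neq 0$.
\end{Lemma}

\begin{proof}
A node whose legs have weights $\pm x_1,\pm x_2,\pm x_3$ contributes
\begin{equation} \label{node}
\max\big(2|x_1|+2|x_2|+2|x_3|,\ 4|x_1|,\ 4|x_2|,\ 4|x_3|\big)
\end{equation}
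to the first sum. The maximum equals its first entry exactly when the $|x_i|$ satisfy the triangle inequalities. A doublet contributes $2\max(|x_v|,|\xi_p|)\geq 2|x_v|$. Hence
$$
2\Delta\ \geq \sum_{v\text{ black}}(2\val(v)-4)|x_v|+\sum_{p\text{ white or free}}|\xi_p| .
$$
If $\Delta(m)\leq 0$, all coordinates on the right vanish and each of our estimates is an equality. Then $\xi_p=0$ for black tails. The triangle inequalities give $x_\sigma=0$ for inner edges, starting from the leaves of each tree.
\end{proof}

\subsection{Examples}

\begin{Example}
Diagrams without vertices are the hypertoric theories. Next let $\Gamma$ be one black vertex with $n$ tails. If $L$ is the diagonal line, we get $GL_2$ with $n$ flavors. If $L=\QQ^n$, we get the star-shaped quiver of the hyperpolygon space, and its dual is the tree of $n-2$ trifundamentals of \cite{BTX}. Finally, a bipartite cubic graph with an automorphism exchanging the colors is self-dual.
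\end{Example}

\begin{Proposition} \label{scope}
Every quiver gauge theory as in Corollary \ref{quiver} comes from a diagram $\sD$ in which each node meets a tail. Under the assumption of part 3), the trees of $\sD^!$ can be chosen with the same property.
\end{Proposition}

\begin{proof}
Take a black vertex for each $i$ with $v_i=2$. An arrow between two such vertices gives $\CC^2\otimes\CC^2\otimes(\chi\oplus\chi^{-1})$ for a weight $\chi$ of the center of $\mathfrak g$, so it is a node with one tail. Every other arrow, and every basis vector of a framing space, gives a doublet or a singlet. The group $\prod GL(v_i)$ acts faithfully because $Q$ is connected and $\mathbf w\neq0$. The rational Lie algebra of its center thus embeds in $\QQ^P$, and we let $L$ be the image.

By hypothesis, a black vertex of valence less than $3$ has exactly two edges and no tails. Erase each such vertex and regard it as an inner edge. A cycle of inner edges would be an unframed connected component of $Q$. So nodes and inner edges form trees, which we take as the white vertices.

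Under the assumption of part 3), each black vertex has at most two edges. For its tree in $\sD^!$, take a chain of nodes with one tail at each node, and put the two remaining edges or tails at the ends.
\end{proof}

Suppose for instance that all $v_i=2$ and no vertex is erased. Then the mirror has an $SL_2$ with one doublet for every arrow of $Q$, a tree of trifundamentals for every vertex of $Q$, and a torus of rank $|Q_1|+\sum w_i-|Q_0|$.

\subsection{The moment map}

\begin{Proposition} \label{ci}
For every diagram, $\cZ=\mu^{-1}(0)\subset M$ is a complete intersection of codimension $\dim G$.
\end{Proposition}

\begin{proof}
Let $H$ be a subtorus of the maximal torus, with centralizer $G^H$. We first show that
\begin{equation} \label{count}
\dim M^H-2\dim (G^H/H)\ \leq\ \dim M-2\dim G .
\end{equation}
Call a weight, a leg or a coordinate \emph{active} if it is nonzero on $\operatorname{Lie} H$. Let $n$ be the number of active $\nu\in\Omega$, and $e$ the number of active $\sigma\in\Sigma$. Then (\ref{count}) says that $n\geq 2e+\dim H$.

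For a block $b$, let $n_b$ be its number of active weights in $\Omega$ and $k_b$ its number of active legs. Here a doublet has the single leg $x_v$, and a singlet has none. We have $n_b\geq k_b$: for a trifundamental, $k_b=1,2,3$ gives $n_b=4$, $n_b\geq 2$, $n_b\geq 3$ respectively. The inequality is strict if all weights of $b$ are active. Let $f$ be the number of such blocks, and $g$ the number of active black vertices and active white tails. An inner edge carries two legs and a black vertex at least three, so
$$
n\ \geq\ f+\sum_b k_b\ \geq\ f+2e+g .
$$
Root each tree at a leaf. Assign each inner edge to its endpoint farther from the root, and each black or free tail to its block. Distinct coordinates are assigned to distinct blocks. If such a block has an inactive weight, then on $\operatorname{Lie}H$ the assigned coordinate is a combination of the other coordinates of the block. Working towards the roots, we get $\dim H\leq f+g$. This proves (\ref{count}).

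The rest is an isotropy argument, like the estimates for null cones in \cite{HSS}. By the Hilbert--Mumford theorem, every point of $\cZ$ is conjugate to a point $y$ with the following property. For some $H$ and some cocharacter $\lambda$ of $H$, the limit $y_0=\lim_{t\to0}\lambda(t)y$ exists and has a closed orbit, and $H$ is a maximal torus of its reductive stabilizer. Thus $y_0$ lies in the set $\cZ_H$ of points of $\cZ\cap M^H$ with finite stabilizer in $G^H/H$. This set is smooth, and the rank $\rho$ of the symplectic form $\omega$ on it is the left side of (\ref{count}).

Fix $(H,\lambda)$, and let $Y$ be the set of $y\in\cZ$ whose limit lies in $\cZ_H$. The orbit directions lie in the kernel of $\omega|_\cZ$, and $\omega|_Y$ is pulled back from $\cZ_H$. So $\omega$ has rank at most $\rho$ on $GY$, and
$$
\dim GY\leq(\dim M+\rho)/2\leq\dim M-\dim G.
$$
There are countably many pairs $(H,\lambda)$, so $\dim\cZ\leq\dim M-\dim G$.
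\end{proof}

\section{The superconformal index}

\subsection{Formal integrals}

Put
$$
s=\hbar^{1/2},\qquad r=(q/\hbar)^{1/2},\qquad q^{1/2}=rs .
$$
The exchange of $r$ and $s$ is denoted by $F\mapsto F^!$. We write $\phi(y)=\prod_{i\geq0}(1-q^iy)$ and $(y)_d=\phi(y)/\phi(q^dy)$.

A \emph{variable} is a pair $x=(m,u)$ of a flux $m\in\QQ$ and a formal fugacity $u$. Variables are written multiplicatively, so that $xx'=(m+m',uu')$ and $x^\lambda=(\lambda m,u^\lambda)$ for $\lambda\in\QQ$. For $y=(n,w)$ put $\langle x,y\rangle=u^nw^m$. For tuples of variables, take the product of these pairings.

A \emph{function} $F$ of $N$ variables assigns to each $m\in\QQ^N$ a formal $\QQ$-linear combination of monomials $r^is^ju^e$, with $i,j\in\ZZ$ and $e\in\QQ^N$. We require that only finitely many terms have $i+j$ below any given bound. The least value of $i+j$ is the \emph{order} of $F$ at $m$. Following \cite{DGG}, we write $F[m,e]$ for the coefficient of $u^e$. Define
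$$
\int F(x)\,dx=\sum_{m\in\QQ}F[m,0],\qquad \widehat F(y)=\int F(x)\langle x,y\rangle\,dx .
$$
Then $\widehat F[n,f]=F[f,-n]$. So the Fourier transform is injective, and its square is $x\mapsto x^{-1}$.

An integral of a product \emph{converges absolutely} if, for fixed external fluxes, the sum of the orders of the factors lies below any given bound for only finitely many fluxes. Such an integral can be computed in any order. It is unchanged by translations and by invertible $\QQ$-linear changes of variables.

\subsection{Building blocks}

Let $\kappa=\phi(s^2)/\phi(r^2)$, so that $\kappa^!=\kappa^{-1}$. For $m\in\ZZ$ define
\begin{align*}
B(x)&=r^{|m|}\prod_\pm\frac{\phi(r^2s\,q^{|m|/2}u^{\pm1})}{\phi(s\,q^{|m|/2}u^{\pm1})},\\
W(x)&=r^{-2|m|}\prod_\pm(1-q^{|m|/2}u^{\pm1})\frac{\phi(s^2q^{|m|/2}u^{\pm1})}{\phi(r^2q^{|m|/2}u^{\pm1})},
\end{align*}
and let both be $0$ for $m\notin\ZZ$. The coefficient $B[m,e]$ is even in $m$ and in $e$, and has order at least $|m|+|e|$. The measure for $SL_2$, the doublet and the trifundamental are
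$$
d_Wx=\tfrac{\kappa}{2}\,W(x^2)\,dx,\qquad D(x,c)=B(cx)B(c/x),
$$
$$
\Phi(x_1,x_2,x_3)=B(x_1x_2x_3)\,B(x_1x_2/x_3)\,B(x_1x_3/x_2)\,B(x_2x_3/x_1).
$$
They are invariant under the inversion of each argument. The mirror measure is $d_W^!x=\frac{1}{2\kappa}W^!(x^2)\,dx$.

\subsection{The index of a diagram}

We use the letters $x_\sigma$, $\xi_p$ also for variables, and write $x^\nu$ for the monomial in all of them given by a weight $\nu$.

\begin{Definition}
Put
$$
F_\Gamma(\xi)=\int\prod_{\nu\in\Omega}B(x^\nu)\prod_{\sigma\in\Sigma}d_Wx_\sigma .
$$
For tuples $a=(a_p)$ and $z=(z_p)$ of variables indexed by $P$, the \emph{index} of $\sD$ is
$$
I_\sD(a,z)=\kappa^{\dim L}\int_L F_\Gamma(a\xi)\,\langle\xi,z\rangle\,d\xi,
$$
where $\xi$ is parametrized using any basis of $L$.
\end{Definition}

The total integrand is supported on a lattice of fluxes and has order $2\Delta$ there. By Lemma \ref{positive} the integrals converge absolutely. When $a$ has flux $0$, the sum runs over the cocharacters of $G$, and $I_\sD$ is the usual superconformal index \cite{IY}. Background fluxes are included as in \cite{KW}. As in \cite{SZ}, the parameters are redundant. In terms of coefficients, with $a=(m_a,u_a)$ and $z=(m_z,u_z)$,
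\begin{equation} \label{coeff}
I_\sD(a,z)=\kappa^{\dim L}\sum_{m\in m_a+L}\ \sum_{e\in -m_z+L^\perp}F_\Gamma[m,e]\,u_a^{e}\,u_z^{m-m_a}.
\end{equation}

\section{Localization computations}

\subsection{Factorization into vertex functions}

The index of $GL_k$ with $N$ flavors is
$$
I_k(a_1,\dots,a_N;y)=\frac{\kappa^k}{k!}\int\prod_{i<j}W(x_i/x_j)\prod_{i=1}^k\Big(\langle x_i,y\rangle\prod_{l=1}^NB(x_i/a_l)\Big)\,dx_1\cdots dx_k .
$$
We need the cases $(k,N)=(1,1),(1,3),(2,3)$. In these cases the order of the integrand grows linearly with the fluxes. For fugacities on the unit circle, the series therefore converges for small $r,s$, to a monomial times a holomorphic function. To prove identities among such series, we may assume that $0<r<s$ are small real numbers with $\log r/\log s$ irrational, and that the fugacities of the $a_l$ are distinct. In this subsection all fluxes are integers.

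For $x=(m,u)$, a number $c$, and $i,j\in\ZZ$, write
$$
X=q^{m/2}u,\qquad X'=q^{-m/2}u,\qquad cx=(m,cu),\qquad x_{[i,j]}=(m+i-j,\ q^{(i+j)/2}u).
$$
So $x\mapsto x_{[i,j]}$ multiplies $(X,X')$ by $(q^i,q^j)$. Let $\mathbf 1=(0,1)$, and put
$$
\{y\}_d=r^d\frac{(s^2y)_d}{(qy)_d},\qquad\text{so that}\qquad \{y\}_{d+e}=\{y\}_d\,\{q^dy\}_e .
$$
The definitions give
\begin{equation} \label{shift}
B(sx_{[i,j]})=B(sx)\,\{X\}_i\{X'\}_j,\qquad W(x)=\frac1{B(sx)B(sx^{-1})} .
\end{equation}
For the first formula it suffices, by the symmetry $m\mapsto-m$, to check $(i,j)=(1,0)$ separately for $m\geq0$ and for $m<0$.

For $J\subset\{1,\dots,N\}$ with $|J|=k$, let
$$
V_J(A;\zeta)=\sum_{d\in\ZZ_{\geq0}^J}\zeta^{|d|}\ \frac{\prod_{i\in J}\prod_{l=1}^N\{A_i/A_l\}_{d_i}}{\prod_{i,j\in J,\ i\neq j}\{A_i/A_j\}_{d_i-d_j}} .
$$
Up to a rescaling of $\zeta$, this is the vertex function \cite{Oko} of $T^*Gr(k,N)$ at the fixed point $J$. Factorizations of the following kind appear in \cite{HKP}.

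\begin{Proposition} \label{factor}
Let $y=(n,w)$ with $n\geq0$, and put $\zeta=q^{n/2}w$, $\zeta'=q^{n/2}w^{-1}$. In the three cases above,
$$
I_k(a;y)=s^{kn}\sum_{|J|=k}\ \prod_{i\in J}\Big(\langle a_i,y\rangle\prod_{l\notin J}B(sa_i/a_l)\Big)\,V_J(A;\zeta)\,V_J(A';\zeta') .
$$
\end{Proposition}

\begin{proof}
Inside the unit circle, $B$ has simple poles at the points $s\mathbf 1_{[i,j]}$ and zeros at $r^2s\mathbf 1_{[i,j]}$, while $W$ has simple poles at $r^2\mathbf 1_{[i,j]}$. Here $i,j\geq0$. The residue of $B\,du/u$ at $s\mathbf 1$ is $\kappa^{-1}$. By (\ref{shift}), its residue at $s\mathbf 1_{[i,j]}$ is $\kappa^{-1}\{1\}_i\{1\}_j$. Also by (\ref{shift}), for fixed flux and $u\to0$,
\begin{equation} \label{decay}
B(qx)/B(x)\to r^2,\qquad W(qx)/W(x)\to r^{-4}.
\end{equation}
Let $C_h$ be the circle $|u|=q^{h/2}$. For $k=1$ and fixed flux, the integral over $C_h$ tends to $0$ by (\ref{decay}). Summing the residues at the points $s(a_l)_{[i,j]}$ gives the formula.

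Let $k=2$, and fix both fluxes. Pass from $C_h\times C_h$ to $C_{h+1}\times C_{h+1}$ by moving first $u_1$ and then $u_2$. Since $q^{1/2}>r^2$, no pole of $W$ is met. Each pole of $B$ that is crossed fixes one variable at a point $s(a_l)_{[i,j]}$ with $i+j=h$, and leaves an integral over the other variable.

Shrink the remaining circle to $0$. The poles of $W$ inside it lie at points $r^2s(a_l)_{[i',j']}$ with $i'\geq i$ and $j'\geq j$, and they are cancelled by zeros of $B(\,\cdot\,/a_l)$. By (\ref{decay}), multiplying one fugacity by $q$ asymptotically multiplies the integrand by $r^2q^n$, and multiplying both gives the factor $r^{12}q^{2n}$. So all remainders tend to $0$. It follows that $I_2$ is the sum of the residues at all pairs
$$
x_1=s(a_{l_1})_{[i_1,j_1]},\qquad x_2=s(a_{l_2})_{[i_2,j_2]} .
$$
These residues are $O(r^{i_1+i_2+j_1+j_2})$, so the sum may be rearranged.

If $l_1\neq l_2$, then $W(a_{l_1}/a_{l_2})$ cancels $B(sa_{l_1}/a_{l_2})B(sa_{l_2}/a_{l_1})$, and (\ref{shift}) gives the term $J=\{l_1,l_2\}$ of the formula.

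Suppose $l_1=l_2$. The function $W(0,u)$ has a double zero at $u=1$, and $1/(\{u\}_d\{u^{-1}\}_{-d})$ has at most a simple pole there. Its residue $\rho(d)$ is odd in $d$, by the symmetry $(u,d)\mapsto(u^{-1},-d)$. Hence $W(x_1/x_2)$ is a constant times $\rho(i_1-i_2)\rho(j_1-j_2)$. All other factors are symmetric in $i_1$ and $i_2$, so these terms cancel.
\end{proof}

By the $q$-binomial theorem, the vertex function for $k=N=1$ is
$$
E(\zeta)=\sum_{d\geq0}\{1\}_d\,\zeta^d=\frac{\phi(rs^2\zeta)}{\phi(r\zeta)},\qquad\text{and}\qquad s^nE(\zeta)E(\zeta')=B^!(y).
$$
Since $B$ is even, Proposition \ref{factor} gives the basic abelian mirror symmetry
\begin{equation} \label{abelian}
\kappa\widehat B=B^!,\qquad\text{that is,}\qquad \kappa B[m,e]=B^![e,m].
\end{equation}

\subsection{A flop identity}

The next identity compares $T^*Gr(2,3)$ with $T^*Gr(1,3)$. It belongs to a known family of wall-crossing formulas \cite{HYY,LSW}; we include a short proof.

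\begin{Lemma} \label{flop}
For $N=3$ we have $V_{\{1,2\}}(A;\zeta)=E(\zeta)\,V_{\{3\}}(A^{-1};\zeta)$.
\end{Lemma}

\begin{proof}
Let $R_d$ be the coefficient of $\zeta^d$ in the difference of the two sides. Then $R_0=0$, and we use induction on $d$. As a function of $A_3\in\CC^*$, the coefficient $R_d$ is rational, with at most simple poles at $q^kA_1$ and $q^kA_2$ for $k\geq1$.

Near $A_3=q^kA_1$, substitute $d_1=k+e$ on the left and $d_3=k+e$ on the right. The rule $\{y\}_{k+e}=\{y\}_k\{q^ky\}_e$ shows that, modulo regular terms,
\begin{align*}
V_{\{1,2\}}(A;\zeta)&\equiv\zeta^k\,\{1\}_k\{A_1/A_3\}_k\,\{A_2/A_1\}_{-k}^{-1}\ V_{\{2,3\}}(A;\zeta),\\
V_{\{3\}}(A^{-1};\zeta)&\equiv\zeta^k\,\{1\}_k\{A_1/A_3\}_k\,\{A_2/A_3\}_{k}\ V_{\{1\}}(A^{-1};\zeta).
\end{align*}
At the pole, $\{A_2/A_3\}_k\{A_2/A_1\}_{-k}=1$. By the induction hypothesis with $1$ and $3$ exchanged, $R_d$ is regular there. The same holds at $q^kA_2$.

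As $y\to0$ or $\infty$, we have $\{y\}_e\to r^{e}$ or $r^{-e}$. Let $\delta_d$ be the coefficient of $\zeta^d$ in $U(\zeta)-E(r\zeta)E(\zeta/r)$, where $U$ is $V_{\{1,2\}}$ for $N=2$. Then $R_d$ tends to $r^d\delta_d$ as $A_3\to\infty$, and to $r^{-d}\delta_d$ as $A_3\to0$. So $R_d$ is constant in $A_3$, and $r^d\delta_d=r^{-d}\delta_d$. For $d\geq1$ this forces $R_d=0$.
\end{proof}

\subsection{$SL_2$ with three flavors}

\begin{Proposition} \label{three}
For all rational fluxes of $a_1,a_2,a_3$,
$$
\int\prod_{l=1}^3D(x,a_l)\,d_Wx=\kappa\int B(za_1a_2a_3)\prod_{l=1}^3B(za_l)\,dz .
$$
\end{Proposition}

\begin{proof}
Proposition \ref{factor} and Lemma \ref{flop} give, term by term,
\begin{equation} \label{ugly}
I_2(a;y)=\langle a_1a_2a_3,y\rangle\,B^!(y)\,I_1(a^{-1};y)
\end{equation}
for integer fluxes with $n\geq0$. Inverting all variables gives the case $n<0$. Both sides vanish unless $n\in\ZZ$ and the fluxes of the $a_l$ are congruent modulo $\ZZ$. Both are multiplied by $\langle b^2,y\rangle$ under $a_l\mapsto ba_l$. So (\ref{ugly}) holds for all rational fluxes.

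Substitute $x_1=b^{1/2}x$, $x_2=b^{1/2}/x$ on the left, and use (\ref{abelian}) on the right. The two sides become the Fourier transforms in $b$ of
$$
\kappa\int\prod_lD(x,b^{1/2}/a_l)\,d_Wx\qquad\text{and}\qquad \kappa^2\int B\Big(\frac b{za_1a_2a_3}\Big)\prod_lB(za_l)\,dz .
$$
These two functions are therefore equal. Now set $b=\mathbf 1$.
\end{proof}

\section{3d mirror symmetry for the index}

\subsection{The kernel}

For $x=(m,u)$ and $y=(n,w)$, define
$$
S(x,y)=\kappa\int D(x,c)\,\langle c,y^2\rangle\,dc .
$$
This is the index of the theory with Higgs branch resolved by $T^*\mathbb P^1$. It is invariant under the inversion of $x$ and of $y$.

\begin{Lemma} \label{kernel}
We have $S(x,y)=S^!(y,x)$. The function $S$ vanishes unless $2m,2n\in\ZZ$, and its order is at least $2|m|+2|n|$.
\end{Lemma}

\begin{proof}
The coefficient of $u^ew^f$ in $S$ is
$$
\kappa\,B[\tfrac f2+m,\ \tfrac e2-n]\ B[\tfrac f2-m,\ \tfrac e2+n] .
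$$
The first claim follows from (\ref{abelian}). The others follow from the support and the order of the coefficients of $B$.
\end{proof}

\begin{Lemma} \label{moves}
We have
\begin{align}
\int\Phi(x_1,x_2,x)\,S(x,y)\,d_Wx&=S(x_1,y)\,S(x_2,y), \label{product}\\
\int S(x_1,y)\,S(x_2,y)\,S(x_3,y)\,d_W^!y&=\Phi(x_1,x_2,x_3). \label{star}
\end{align}
\end{Lemma}

A hyperbolic analogue of (\ref{product}) is the product formula of Halln\"as--Ruijsenaars \cite{HR}.

\begin{proof}
If $x$ and $c$ have fluxes $m$ and $k$, then $D(x,c)$ has order $2\max(|m|,|k|)$ and $d_Wx$ has order $-4|m|$. So the integrals with three doublets below converge absolutely.

We have $\Phi(x_1,x_2,x)=D(x,x_1x_2)D(x,x_1/x_2)$. Apply Proposition \ref{three} with $(a_1,a_2,a_3)=(x_1x_2,\,x_1/x_2,\,c)$. The left side of (\ref{product}) becomes
$$
\kappa^2\iint D(x_1,zcx_1)\,D(x_2,zx_1)\,\langle c,y^2\rangle\,dz\,dc .
$$
In the variables $c_1=zcx_1$ and $c_2=zx_1$ we have $c=c_1/c_2$, so this is $S(x_1,y)S(x_2,y^{-1})$. This proves (\ref{product}).

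Next, Proposition \ref{three} gives
$$
\int\prod_{l=1}^3S(x,y_l)\,d_Wx=\kappa^4\int B(za_1a_2a_3)\prod_{l=1}^3B(za_l)\langle a_l^2,y_l\rangle\ dz\,da_1\,da_2\,da_3 .
$$
Put $b_0=za_1a_2a_3$ and $b_l=za_l$, so that $a_l^2=b_0b_l^2/(b_1b_2b_3)$. The integral splits into four Fourier transforms of $B$. By (\ref{abelian}) it equals
$$
B^!(y_1y_2y_3)\prod_{l=1}^3B^!\Big(\frac{y_l^2}{y_1y_2y_3}\Big)=\Phi^!(y_1,y_2,y_3).
$$
Exchanging $r$ and $s$ and using Lemma \ref{kernel}, we obtain (\ref{star}).
\end{proof}

\subsection{Trees}

Let $\tau$ be a trivalent tree with variables $x_1,\dots,x_k$ on its leaves. Define $\Phi_\tau$ by multiplying the functions $\Phi$ of all nodes and integrating each inner edge with $d_W$. This converges absolutely by Lemma \ref{positive}, applied to one white vertex with $k$ tails.

\begin{Proposition} \label{tree}
For every trivalent tree with $k\geq3$ leaves,
$$
\Phi_\tau(x_1,\dots,x_k)=\int\prod_{i=1}^kS(x_i,y)\,d_W^!y .
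$$
In particular, the index of a diagram does not depend on the choice of trees.
\end{Proposition}

\begin{proof}
The case $k=3$ is (\ref{star}). For $k>3$, choose a node carrying two leaves, say $x_1$ and $x_2$. By induction,
$$
\Phi_\tau=\iint\Phi(x_1,x_2,x)\,S(x,y)\prod_{i=3}^kS(x_i,y)\ d_W^!y\ d_Wx .
$$
By (\ref{node}) and Lemma \ref{kernel}, the integrand has order at least $2|m|+(2k-6)|n|$, where $m,n$ are the fluxes of $x,y$. So we may integrate over $x$ first and use (\ref{product}).
\end{proof}

\subsection{The main theorem}

\begin{Theorem} \label{main}
For every diagram $\sD$,
$$
\langle a,z\rangle\,I_\sD(a,z)=I_{\sD^!}(z,a^{-1})^! .
$$
\end{Theorem}

\begin{proof}
Give a variable $x_v$ to each black vertex $v$ and a variable $y_{v'}$ to each white vertex $v'$. Proposition \ref{tree} turns the definition of $F_\Gamma$ into
\begin{equation} \label{big}
F_\Gamma(\xi)=\int\prod_{\text{edges }vv'}S(x_v,y_{v'})\ \prod_{p\in P}T_p(\xi_p)\ \prod_vd_Wx_v\prod_{v'}d_W^!y_{v'} ,
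\end{equation}
where the factors $T_p$ are listed in the middle column:
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
p & T_p(\xi) & \kappa\,\widehat{T_p}(\xi)\\ \hline
\text{free} & B(\xi) & B^!(\xi)\\
\text{black, at }v & D(x_v,\xi) & S^!(\xi^{1/2},x_v)\\
\text{white, at }v' & S(\xi^{1/2},y_{v'}) & D^!(y_{v'},\xi)
\end{array}
$$
In the right column, the first entry is (\ref{abelian}). The second follows from the definition of $S$ and Lemma \ref{kernel}. The third follows from the second by exchanging $r,s$ and inverting the Fourier transform.

Let $m_v$ denote the flux at a vertex of either color. Each edge or tail at $v$ contributes at least $2|m_v|$ to the order of the integrand of (\ref{big}), and the measure contributes $-4|m_v|$. So the order is at least
$$
\sum_{v}(2\val(v)-4)\,|m_v|\ \geq\ 2\sum_v|m_v| .
$$
For fixed $m_v$, it also grows linearly with the fluxes of the tails. Hence (\ref{big}) and its Fourier transform in all the $\xi_p$ converge absolutely, and we may transform under the integral sign.

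By Lemma \ref{kernel}, each edge factor equals $S^!(y_{v'},x_v)$. Thus replacing the middle column by the right one gives the formula (\ref{big}) for $\Gamma^!$, with $r$ and $s$ exchanged. In other words,
$$
\kappa^{|P|}\,\widehat{F_\Gamma}=F_{\Gamma^!}^{\,!},\qquad\text{or}\qquad \kappa^{|P|}F_\Gamma[m,e]=F_{\Gamma^!}^{\,!}[-e,m].
$$
Now apply (\ref{coeff}) to $\sD^!$, naming the summation indices $(-e,m)$:
$$
I_{\sD^!}(z,a^{-1})^!=\kappa^{-\dim L^\perp}\sum_{-e\in m_z+L^\perp}\ \sum_{m\in m_a+L}\kappa^{|P|}F_\Gamma[m,e]\,u_z^{m}\,u_a^{e+m_z}.
$$
By (\ref{coeff}) for $\sD$, this is $u_a^{m_z}u_z^{m_a}I_\sD(a,z)$.
\end{proof}

\section{Higgs and Coulomb branches}

\subsection{Hilbert series}

Let $\Lambda^+$ be the set of dominant cocharacters of $G$, and let $\mathsf W_m$ be the stabilizer of $m$ in the Weyl group $\mathsf W$. Let $P_m(r)$ be the Hilbert series of $\CC[\ft]^{\mathsf W_m}$, with linear forms in degree $2$. The \emph{monopole formula} of \cite{CHZ} is
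$$
\sum_{m\in\Lambda^+}r^{2\Delta(m)}\,u_z^{\xi(m)}\,P_m(r).
$$
When $M=T^*N$, it is the character of $\CC[\cM_C]$ \cite[\S2(iii)]{BFN}.

\begin{Corollary} \label{hilbert}
The monopole formula of $\sD$ is the character of $\CC[\cM_H(\sD^!)]$, where $r$ records the degree and $u_z$ the weight under the torus of the tails.
\end{Corollary}

\begin{proof}
We use the two limits of \cite{RW}. Let $a$ and $z$ have flux $0$. By Lemma \ref{positive}, the index is then a power series in $r$ and $s$.

At $s=0$ we have $B=r^{|m|}$ and $\kappa=(1-r^2)^{-1}$. Also $W=r^{-2|m|}$ for $m\neq0$, and $W=\prod_\pm(1-u^{\pm1})/(1-r^2u^{\pm1})$ for $m=0$. The Weyl integration formula turns the index into the monopole formula.

At $r=0$ only the flux $0$ survives. There $B=\prod_\pm(1-su^{\pm1})^{-1}$, $\kappa=1-s^2$, and $W=\prod_\pm(1-u^{\pm1})(1-s^2u^{\pm1})$. The index becomes the character of the invariant part of the Koszul complex of $\mu$. By Proposition \ref{ci}, this is the character of $\CC[\cM_H]$. Now put $s=0$ in Theorem \ref{main}.
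\end{proof}

\subsection{The Coulomb branch of a polarized diagram}

A diagram with chosen trees is \emph{polarized} if every node meets a tail. Choose one such tail at each node and call it \emph{marked}. Then $M=T^*N$, where the weights of $N$ are
$$
\tfrac12\xi_p\pm x_1\pm x_2,\qquad \xi_p\pm x_v,\qquad \xi_p
$$
for a node with marked tail $p$, a black tail and a free tail respectively. Here $\pm x_1$, $\pm x_2$ are the weights of the two other legs of the node.

\begin{Theorem} \label{branches}
If $\sD$ is polarized, there is an isomorphism of graded algebras $\CC[\cM_H(\sD^!)]\cong\CC[\cM_C(\sD)]$. It preserves the Poisson bracket, suitably normalized.
\end{Theorem}

Until the last step of the proof we assume $L=\QQ^P$, so that the gauge group $G^!$ of $\sD^!$ is semisimple. Colors always refer to $\Gamma$.

Let $J_G\to\ft/\mathsf W$ be the Coulomb branch of $(G,0)$. By \cite{BFM} it is the group scheme of regular centralizers of the Langlands dual group $G^\vee$. Over the regular locus it is $(\ft^{\mathrm{reg}}\times T^\vee)/\mathsf W$. The weights $\nu$ of $N$ define a rational section $\varepsilon=\prod_\nu\nu(\cdot)^\nu$, where the exponent $\nu$ is read as a cocharacter of $T^\vee$.

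\begin{Theorem}[Teleman {\cite[Theorem 1]{Tel}}] \label{teleman}
Suppose that the connected group $G\subset GL(N)$ contains the scalars. Then $\CC[\cM_C]$ is the algebra of regular functions on $J_G$ that remain regular after translation by $\varepsilon$.
\end{Theorem}

Teleman states this with a mass parameter for the scalars, which under our assumption is absorbed by a translation of $\ft$. The assumption holds for $L=\QQ^P$. The embedding into $\CC[J_G]$ is Poisson and $\CC[\ft]^{\mathsf W}$-linear, and it preserves the grading by $\pi_1(G)$. Give $\ft^*$ degree $2$ and the functions on $T^\vee$ degree $0$; then the embedding changes degrees by a linear function on $\pi_1(G)$ \cite[\S\S2, 5]{BFN}. Composing with the inversion of $J_G$, we may replace $\varepsilon$ by $\varepsilon^{-1}$.

We need coordinates on $J_G$. Identify $\CC^2$ with the polynomials of degree at most $1$ in a variable $w$, with basis $(1,w)$. Multiplication by $w$ modulo $w^2-c$ is the matrix $C(c)=\left(\begin{smallmatrix}0&c\\1&0\end{smallmatrix}\right)$. Its centralizer in $SL_2$ is
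$$
J_c=\{\alpha+\beta C(c)\mid\alpha^2-c\beta^2=1\}.
$$
For $c=x^2$ and $j\in J_c$, put $\eta(j)=\alpha+\beta x$. Let $\widetilde J$ be the variety of tuples
$$
(c_\sigma,\ j_\sigma\in J_{c_\sigma})_{\sigma\in\Sigma},\qquad(\xi_p,\ t_p\in\CC^*)_{p\in P}.
$$
Put $y_\sigma=\eta(j_\sigma)^2$. Put $y_p=t_p^2$ for black tails and $y_p=t_p$ for the others. A cocharacter $m$ of $G$ gives the function $\prod y_\sigma^{x_\sigma(m)}\prod y_p^{\xi_p(m)}$ on $T^\vee$.

The weights of $N$ generate the character lattice of the maximal torus of $G$. So $J_G$ is the quotient of $\widetilde J$ by a finite group, with one generator for each node and each black tail. The generator multiplies by $-1$ the coordinate $j_\sigma$ or $t_p$ of each leg and tail of that block. The section $\varepsilon$ is given by
\begin{equation} \label{eps}
y_\sigma=\prod_\nu\nu^{\partial\nu/\partial x_\sigma},\qquad y_p=\prod_\nu\nu^{\partial\nu/\partial\xi_p}.
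\end{equation}

\subsection{Two charts on the mirror Higgs branch}

Identify $\fsl_2$ with its dual by the trace form. For a black vertex $v$, let $\cZ_v$ be the zero fiber of the moment maps of the inner edges in its tree of trifundamentals. A point of the zero fiber $\cZ^!$ of $\sD^!$ consists of the following data:
\begin{enumerate}[$\bullet$]
\item a point of each $\cZ_v$, with a moment map $\mu_\ell\in\fsl_2$ for each edge or tail $\ell$ at $v$;
\item for each white tail $p$, a pair $(b,b^*)\in T^*\CC^2$, with $\xi_p=b^*(b)$ and $\mu_p=b\otimes b^*-\xi_p/2$;
\item for each free tail $p$, a pair $(b,b^*)\in T^*\CC$, with $\xi_p=b^*b$.
\end{enumerate}
These satisfy $\sum\mu_\ell=0$ at each white vertex. For a black tail $p$, let $\xi_p$ be the upper left entry of $\mu_p$, and let $t_p$ act on the leg $p$ by $\diag(t_p,t_p^{-1})$. For the other tails let $t_p$ act by $(t_pb,t_p^{-1}b^*)$. In all cases $\xi_p$ is the moment map of the tail.

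As in the bending system of \cite{KM}, the tree of a white vertex cuts the polygon $\sum\mu_\ell=0$ into \emph{triangles}
\begin{equation} \label{triangle}
\mu_1+\mu_2+b\otimes b^*-\xi/2=0 .
\end{equation}
There is one triangle for each node. The pair $(b,b^*)$ belongs to its marked tail, and $\mu_1,\mu_2$ are the sums of the $\mu_\ell$ over its two other branches. For an inner edge $\sigma$, define $c_\sigma$ by $\mu^2=c_\sigma$, where $\mu$ is the sum on either side. The three moment maps of a trifundamental have the same square, a multiple of the hyperdeterminant. So all $\mu_\ell$ at a black vertex $v$ have the same square, which we call $c_v$.

A \emph{frame} for $\mu\in\fsl_2$ is an element $g\in SL_2$ with $\mu=gC(c)g^{-1}$. Let $\iota=\diag(\sqrt{-1},-\sqrt{-1})$. Conjugation by $\iota$ sends $C(c)$ to $-C(c)$ and inverts $J_c$. We now list standard pieces, all polynomial in the coordinates $c,\xi$.

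\begin{enumerate}[(a)]
\item \emph{Black vertices.} Consider
$$
c\,(1\otimes1\otimes1)+w\otimes w\otimes1+w\otimes1\otimes w+1\otimes w\otimes w=\frac{(w+x)^{\otimes3}-(w-x)^{\otimes3}}{2x}.
$$
The vectors $w\pm x$ are eigenvectors of $C(c)$, and their determinant is $2x$. So $J_c$ acts on this tensor in the same way through all three legs, and a fixed multiple of it has all three moment maps equal to $C(c)$. Place that multiple at every node of the tree of $v$, and apply $\iota$ on one side of each inner edge. This gives $Q_v(c)\in\cZ_v$ with all $\mu_\ell=C(c)$. Modulo the inner gauge groups, $J_c$ acts on $Q_v(c)$ in the same way through every leaf.

\item \emph{Unmarked white tails.} Take $b=w+\xi/2$ and $b^*(f)=f(\xi/2)$. Then $\mu_p=C(\xi^2/4)$, and an element $j$ of its centralizer acts as $t_p=\eta(j)$, with $x=\xi/2$.

\item \emph{Triangles.} Put $\chi=w^2-c_1$ and $\chi'=(w-\xi/2)^2-c_2$. Let $K,K'$ be multiplication by $w$ modulo $\chi,\chi'$. Let $b=\chi-\chi'$, and let $b^*$ be the coefficient of $w$. Then $K'=K+b\otimes b^*$, so $\mu_1=K$ and $\mu_2=\xi/2-K'$ satisfy (\ref{triangle}). Take the frames $g_1=1$ and $g_2=\left(\begin{smallmatrix}1&-\xi/2\\0&1\end{smallmatrix}\right)\iota$.

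\item \emph{Black tails.} Take $\mu_p=\left(\begin{smallmatrix}\xi&c-\xi^2\\1&-\xi\end{smallmatrix}\right)$, with frame $g=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$.

\item \emph{Free tails.} Take $(b,b^*)=(\xi,1)$.
\end{enumerate}

Given a point of $\widetilde J$, assemble these pieces as follows. In each white tree, move the framed triangles by $SL_2$ so that the two frames at each inner edge $\sigma$ satisfy $g'=gj_\sigma\iota$. The remaining frames correspond to the leaves of the $Q_v(c_v)$ and to the unmarked white tails; let each act on its leaf or tail. Finally, act by $j_v$ on $Q_v(c_v)$ before applying the frames, and act by all the $t_p$. The result is a point of $\cZ^!$, and we obtain a morphism
$$
\Psi_+:\widetilde J\to\cM_H(\sD^!).
$$
By construction it has the following property.
\begin{equation} \label{frames}
\begin{minipage}{0.85\textwidth}
Replacing a frame $g$ by $gj$ has the same effect as multiplying the coordinate $j_\sigma$ of that leg by $j$, or, for an unmarked white tail, multiplying $t_p$ by $\eta(j)$.
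\end{minipage}
\end{equation}
Negating both frames of a triangle together with $(b,b^*)$ is the action of $-1\in SL_2$. Negating both $g$ and $t_p$ at a black tail changes nothing. Hence $\Psi_+$ factors through $J_G$.

Define $\Psi_-:J_G\to\cM_H(\sD^!)$ in the same way, but transpose the pieces (c), (d), (e):
$$
\mu\mapsto\mu^T,\qquad(b,b^*)\mapsto(b^{*T},b^T),\qquad g\mapsto g^-=\sqrt{-1}\,(g^T)^{-1}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$

\begin{Lemma} \label{charts}
There is a central element $\gamma\in G^\vee$ such that $\Psi_-(j)=\Psi_+(\varepsilon^{-1}\gamma j)$ for general $j\in J_G$.
\end{Lemma}

\begin{proof}
By (\ref{frames}) we can compare one piece at a time. For a free tail, transposition multiplies $y_p$ by $\xi^{-1}$. For a black tail,
$$
g^-=\sqrt{-1}\,\diag\big((c-\xi^2)^{-1},1\big)\cdot g\cdot(C(c)-\xi).
$$
Normalize the outer factors to have determinant $1$. We see that $y_p$ is multiplied by $-1/((\xi+x)(\xi-x))$, and $y_v$ by $(\xi-x)/(\xi+x)$.

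Consider a triangle. Let $R$ be the product of its four weights $\xi/2\pm x_1\pm x_2$, and assume $R\neq0$. Then $b=-\chi'(K)\cdot1$ is a cyclic vector for $K$, and $b^{*T}$ is one for $K^T$. Let $h\in GL_2$ satisfy $hKh^{-1}=K^T$ and $hb=b^{*T}$. Evaluating on the vectors $K^ib$ gives $b^Th=b^*$. So $h^{-1}$ carries the transposed triangle to the standard one, and $h^{-1}g_k^-=g_kj_k$ with $j_k$ commuting with $C(c_k)$.

The vector $g_k^-\cdot1$ is a constant multiple of $b^{*T}$. Hence, up to a constant, $j_k$ is multiplication by the polynomial $g_k^{-1}b$. Computing these polynomials, we find
$$
j_1=\mathrm{const}\cdot\big((C(c_1)-\xi/2)^2-c_2\big),\qquad j_2=\mathrm{const}\cdot\big((C(c_2)-\xi/2)^2-c_1\big).
$$
In particular $\lambda=(\det h)^{1/2}$ is a constant times $R^{-1/2}$. The element $\lambda h^{-1}\in SL_2$ carries the transposed triangle to $(\mu_1,\mu_2,\lambda b,\lambda^{-1}b^*)$, with frames $g_k\cdot\lambda j_k$. So the coordinate $y_p$ of the marked tail is multiplied by $\lambda$, and
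$$
\eta(\lambda j_k)^2=\prod_\nu\nu^{-\partial\nu/\partial x_k},
$$
where $\nu$ runs over the four weights.

Multiply the contributions of all pieces and compare with (\ref{eps}). We obtain $\varepsilon^{-1}$ exactly in the coordinates $y_\sigma$, and up to constants in the coordinates $y_p$. The $y_\sigma$ are the positive roots of $G^\vee$, so the discrepancy $\gamma$ is central.
\end{proof}

\begin{Lemma} \label{injective}
The scheme $\cZ^!$ is reduced, and the $G^!$-orbits of the points assembled for $\Psi_+$ are dense in it. In particular $\Psi_+^*$ is injective.
\end{Lemma}

\begin{proof}
The scheme $\cZ_v$ is built by attaching one trifundamental at a time. Each step is a base change of the moment map $\CC^2\otimes\CC^4\to\fsl_2$. This map is flat, since its zero fiber has dimension $5$, and its fibers over $c\neq0$ are isomorphic to $SO_4/SO_2$. So $\cZ_v$ is reduced and irreducible.

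Choose one tail at each white vertex. Let $Y$ be the product of the $\cZ_v$ and of the spaces of all other white and free tails. Apply Proposition \ref{ci} to $\Gamma^!$ with $L=0$ and with $L$ a coordinate line. It shows that $\cZ^!$ is a complete intersection, and that no $\xi_p$ vanishes on a component of it. So the open set $U\subset\cZ^!$ where the chosen $\xi_p$ are nonzero is dense.

The group $O_2$ acts on $T^*\CC^2=\CC^2\otimes\CC^2$, simply transitively on each fiber of $\mu_p$ with $\xi_p\neq0$. Thus $U$ is a torsor for a power of $O_2$ over an open subset of $Y$. It follows that $\cZ^!$ is reduced and that this group permutes its components transitively.

Let $\delta$ be the product of all $c_\sigma$, all $\xi_p$ and all weights of $N$. It is a polynomial in $c,\xi$, and the groups $O_2$ preserve it up to sign. It is nonzero at a general assembled point, hence on a dense subset of $\cZ^!$.

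It remains to see that a point with $\delta\neq0$ is gauge equivalent to an assembled one. Choose frames on all legs. A trifundamental with nonzero hyperdeterminant is a sum of two decomposable tensors, formed from the eigenvectors of its moment maps. So it differs from (a) by an element of $J_c$. In a triangle, $K=\mu_1$ and $K'=\xi/2-\mu_2$ have no common eigenvalue, so $b^*$ is a cyclic covector for $K$. Hence $(K,b^*)$ is $GL_2$-conjugate to the pair in (c), and $b$ is then determined by $\chi'$. The pieces (b), (d), (e) are unique up to $t_p$. Finally, two frames for the same $\mu$ differ by an element of $J_c$, and (\ref{frames}) applies.
\end{proof}

\subsection{Proof of Theorem \ref{branches}}

Central elements of $G^\vee$ are regular sections of $J_G$. So Theorem \ref{teleman} and Lemmas \ref{charts} and \ref{injective} give an injection
$$
\Psi_+^*:\CC[\cM_H(\sD^!)]\hookrightarrow\CC[\cM_C(\sD)].
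$$
It is equivariant for the torus of the tails, which acts on the right through the grading by $\pi_1(G)$.

Let $d=\diag(\tau,\tau^{-1})$, so that $C(\tau^4c)=\tau^2\,d\,C(c)\,d^{-1}$. Replace $(c,\xi)$ by $(\tau^4c,\tau^2\xi)$ in (a)--(e). Then each frame is conjugated by $d$. Each tensor and each pair $(b,b^*)$ is multiplied by $\tau$, up to the action of $d$ and of a power of $\tau$ in the torus of the tails. So on functions of weight $\lambda$ under this torus, $\Psi_+^*$ shifts the degree by a linear function $\ell(\lambda)$.

By Corollary \ref{hilbert}, the two algebras have the same character. This character is invariant under $\lambda\mapsto-\lambda$, so the inversion of $J_G$ does not affect it. Comparing the lowest degrees in weight $\lambda$ gives $\ell(\lambda)\geq0$. The same holds for $-\lambda$, so $\ell(\lambda)=0$. Thus $\Psi_+^*$ is a graded injection between algebras with the same Hilbert series, and it is an isomorphism.

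To compare the Poisson brackets, pull back the symplectic form of the mirror representation along the assembly map $\widetilde J\to\cZ^!$. On the unit section the pullback is a polynomial $2$-form of degree $2$. All coordinates $c,\xi$ have degree at least $2$, so it vanishes there. Translation in $y_p$ is the Hamiltonian flow of $\xi_p$. Translation in $y_\sigma$ moves one leaf, or one side of a polygon, by the centralizer of its own moment map, so it is the flow of $x_\sigma$. Hence the pullback is, up to sign, the standard form
$$
\sum_\sigma dx_\sigma\wedge d\log y_\sigma+\sum_p d\xi_p\wedge d\log y_p .
$$
By the density statement of Lemma \ref{injective}, $\Psi_+^*$ is Poisson.

Finally let $L$ be arbitrary, and write $\widetilde\sD=(\Gamma,\QQ^P)$, with gauge group $\widetilde G$. By \cite[Proposition 3.18]{BFN}, $\cM_C(\sD)$ is the Hamiltonian reduction of $\cM_C(\widetilde\sD)$ by the torus dual to $\widetilde G/G$. This torus has Lie algebra $L^\perp_\CC$, and its moment map consists of the linear forms in $\xi$ that vanish on $L$. By definition, $\cM_H(\sD^!)$ is the reduction of $\cM_H(\widetilde\sD^!)$ by the same torus with the same moment map. The isomorphism for $\widetilde\sD$ therefore descends to $\sD$. \qed

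Corollary \ref{quiver} follows from Proposition \ref{scope} and Theorems \ref{main} and \ref{branches}.

\end{document}
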